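\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\lt}{\otimes^{\mathbf{L}}}
\newcommand{\done}{\hfill$\Box$\bigskip}

\begin{document}

\title[Vanishing of Andr\'e-Quillen homology]{On the Vanishing of Andr\'e-Quillen Homology without Finiteness Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R\to A$ be any map of commutative rings, or of simplicial commutative rings with bounded homotopy, and let $A\to\F$ be a map to a field of characteristic $p>0$. We prove that if $D_s(A|R;\F)$ vanishes for $s\gg0$, then it vanishes for $s\geq3$, and for $s\geq2$ when $A\lt_R\F$ is bounded. No Noetherian or finite-type hypothesis is made. This extends Turner's algebraic Serre theorem and the known solutions, in characteristic $p$, of Quillen's two conjectures. For Noetherian local rings, we show that it is enough to assume vanishing in the range $a\leq s\leq(2p+2)a$ for infinitely many $a$.
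\end{abstract}

\maketitle

\section{Introduction}

Let $D_*(A|R;M)$ be the homology of commutative algebras defined by M. Andr\'e \cite{And} and D. Quillen \cite{Qui2}. Two conjectures of Quillen \cite[5.6, 5.7]{Qui2} predict that, if this homology stops at all, it stops almost at once. They have the following local form.

\begin{conjecture}\label{conj}
Let $R\to A$ be a local map of Noetherian local rings, and let $\F$ be the residue field of $A$. Suppose $D_s(A|R;\F)=0$ for $s\gg0$. Then:
\begin{itemize}
\item[(1)] $D_s(A|R;\F)=0$ for $s\geq2$, if $A$ has finite flat dimension over $R$;
\item[(2)] $D_s(A|R;\F)=0$ for $s\geq3$, in any case.
\end{itemize}
\end{conjecture}

Part (1) is a theorem of L. Avramov \cite{Avr}, which B. Briggs and S. Iyengar \cite{BI} strengthened to a rigidity theorem. Part (2) was proved for algebra retracts in \cite{AI}, and for Cohen-Macaulay $R$ of characteristic $2$ by J. Turner \cite{Tur4}. In positive characteristic it has now been settled by T. Sch\"urg \cite{Sch}, who also describes related work of Liu. Sch\"urg treats simplicial rings with finite Noetherian homotopy as well.

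Our starting point is Turner's simplicial version of (1). We use the following terms, adapted from \cite{Tur1}.

\begin{definition}
A simplicial commutative ring $A$ is {\bf bounded} if $\pi_sA=0$ for $s\gg0$. If $A$ is a simplicial augmented $\F$-algebra, put $H^Q_*(A)=D_*(A|\F;\F)$. Then:
\begin{itemize}
\item[(1)] $A$ is {\bf $Q$-bounded} if the indecomposables $Q\pi_*A$ vanish in large degrees;
\item[(2)] $A$ has {\bf finite simplicial dimension} if $H^Q_s(A)=0$ for $s\gg0$;
\item[(3)] $A$ has {\bf finite-type homology} if every $H^Q_s(A)$ is finite dimensional.
\end{itemize}
\end{definition}

The main theorem of \cite{Tur1} says that, in positive characteristic, an algebra satisfying (2) and (3) is bounded exactly when it is a complete intersection; see also \cite{Tur2}. The proof compares Poincar\'e series, and so depends on (3). The other results above assume Noetherian conditions. We show that in positive characteristic all of these finiteness assumptions can be removed.

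\begin{theorem}\label{main}
Let $R\to A\to\F$ be maps of simplicial commutative rings, where $\F$ is a field of characteristic $p>0$. Suppose $D_s(A|R;\F)=0$ for $s\gg0$.
\begin{itemize}
\item[(1)] If $A\lt_R\F$ is bounded, then $D_s(A|R;\F)=0$ for $s\geq2$.
\item[(2)] If $R$ and $A$ are bounded, then $D_s(A|R;\F)=0$ for $s\geq3$.
\end{itemize}
\end{theorem}

Thus both parts of \ref{conj} hold for every map of commutative rings, at every prime of positive residue characteristic. The maps $\F\to\F[x]/(x^2)\to\F$ show that the two bounds are sharp. Even for ordinary rings, the theorem fails in characteristic zero, and it fails if $\F$ is replaced by arbitrary coefficient modules. Examples are given in Section 5.

\begin{corollary}\label{ci}
Let $A$ be a bounded simplicial augmented $\F$-algebra of finite simplicial dimension, with $\operatorname{char}\F>0$. Then $A$ is a complete intersection. More precisely, there are vector spaces $V$, $W$ and a cofibration sequence
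$$S(V,0)\to A\to S(W,1),$$
where $S(V,n)$ is the free algebra on $V$ in degree $n$.
\end{corollary}

{\em Proof.} Take for $V$ the augmentation ideal of $A_0$. The cofibre $C$ of $S(V,0)\to A$ is connected. By transitivity and Theorem \ref{main}(1), $H^Q_s(C)=0$ for $s\geq2$. So $S(\pi_1C,1)\to C$ is a weak equivalence, by Lemma \ref{white}. \done

The algebra $S(W,1)$ is unbounded when $W$ is infinite dimensional, so the converse of \ref{ci} does need finite type. For connected algebras we recover an equivalence by using $Q$-boundedness, the condition in the Vanishing Conjecture of \cite{Tur1}.

\begin{theorem}\label{qb}
Let $A$ be a connected simplicial augmented $\F$-algebra of finite simplicial dimension, with $\operatorname{char}\F>0$. Then $A$ is $Q$-bounded if and only if $A\simeq S(H^Q_1(A),1)$.
\end{theorem}

Our method also bounds the gaps in the homology, with no assumption on flat dimension.

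\begin{theorem}\label{gap}
Let $R\to A\to\F$ be maps of simplicial commutative rings, both surjective on $\pi_0$, where $\F$ is a field of characteristic $p>0$. Suppose that the kernel of $\pi_0R\to\F$ is generated by $e$ elements, and that $\pi_iR=\pi_iA=0$ for $i>b$. If $n\geq4$ and $D_n(A|R;\F)\neq0$, then $D_s(A|R;\F)\neq0$ for some $s$ with
$$n<s\leq(2p+1)n+4p(b+e).$$
\end{theorem}

This strengthens \ref{conj}(2) in the Noetherian case itself.

\begin{corollary}
Let $R\to A$ be a local map of Noetherian local rings, and let the residue field $\F$ of $A$ have characteristic $p>0$. Suppose that, for infinitely many $a$, we have $D_s(A|R;\F)=0$ whenever $a\leq s\leq(2p+2)a$. Then $D_s(A|R;\F)=0$ for all $s\geq3$.
\end{corollary}

{\em Proof.} A Cohen factorization replaces $R\to A$ by a surjection of Noetherian local rings without changing $D_s$ for $s\geq2$; see \cite[\S1]{Avr}. Let $e$ be the embedding dimension of its source. Suppose $D_n\neq0$ for some $n\geq4$. Choose $a>\max(n,4pe)$ as in the hypothesis, and then increase $n$ to the last degree below $a$ with $D_n\neq0$. Theorem \ref{gap} gives a non-zero group with $a\leq s\leq(2p+2)a$, a contradiction. So $D_s=0$ for $s\geq4$, and Theorem \ref{main} gives $D_3=0$. \done

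We do not know whether the linear bound in \ref{gap} has the best possible order.

The idea of mapping onto the top homology group and applying homotopy operations there is due to Turner \cite{Tur3,Tur4}, in characteristic $2$. Our operations $\theta_{p^s}$ are a form of the iterated operations that he used, and that Sch\"urg \cite{Sch} uses at all primes. Sch\"urg also uses the fact that high powers of a connected ideal map trivially to a bounded module.

The new step is a nilpotence theorem for a single class in the kernel of the relative Hurewicz map (Theorem \ref{nil}). One class involves only finitely many elements of $\pi_0$, and this removes the finiteness conditions. The explicit exponent gives Theorem \ref{gap}.

\subsection*{Organization of this paper}
Section 2 collects the homotopy theory we need and introduces the operations $\theta_w$. In Section 3, we attach to each homology class an obstruction lying in the kernel of a Hurewicz map. In Section 4, we prove that $\theta_w$ kills such obstructions for large $w$. Section 5 contains the proofs of the three theorems, followed by examples.

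\section{Homotopy Theory of Simplicial Commutative Rings}

All rings are commutative. A simplicial ring {\em over} a field $\F$ is one equipped with a map to $\F$. A simplicial module is {\em $r$-connective} if its homotopy vanishes in degrees less than $r$. We write $S^j$ for the $j$th symmetric power, $S(V,n)=S(K(V,n))$, and $\iota_n$ for the fundamental class of $S(\F,n)$.

A map $R\to A$ is {\em free} if each $A_t$ is a polynomial ring over $R_t$, on sets of variables preserved by the degeneracies. Every map is a free map followed by a weak equivalence \cite[II.4]{Qui1}. For a free map over $\F$,
$$D_*(A|R;\F)=\pi_*(\Omega_{A|R}\otimes_A\F),$$
and the universal derivation induces the {\em Hurewicz map} $h:\pi_*A\to D_*(A|R;\F)$, which is natural in the pair $R\to A$.

We use the standard formal properties of $D_*$ from \cite{And,Qui2,Qui3}. It has a transitivity sequence and is invariant under derived base change. It commutes with extension of the field $\F$ and with filtered colimits of pairs. We also need the following results of Quillen; see \cite[\S\S7--8]{Qui3} and, for (3), \cite[6.12]{Qui2}.

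\begin{proposition}\label{std}
\begin{itemize}
\item[(1)] If the augmentation ideal of a simplicial augmented $\F$-algebra $T$ is $n$-connective, $n\geq1$, then $H^Q_s(T)=0$ for $s<n$ and $h:\pi_nT\cong H^Q_n(T)$.
\item[(2)] $\pi_*S(V,1)$ is the exterior algebra on $V$, with $\pi_*S^aK(V,1)$ concentrated in degree $a$. If $M$ is a $2$-connective simplicial vector space, then $S^bM$ is $2b$-connective.
\item[(3)] Let $I$ be an ideal of a simplicial ring $P$, with $\pi_0I=0$ and each $I_t$ quasi-regular in $P_t$. Then $I^r$ is $r$-connective.
\end{itemize}
\end{proposition}

A maximal ideal $I_t$ with residue field $k$ is quasi-regular when $\operatorname{Tor}^{P_t}_*(k,k)$ is the exterior algebra on $I_t/I_t^2$. This holds whenever $P_t$ is a polynomial ring over $\Z$ or over a field, on any set of variables. Indeed, its localization at $I_t$ is a filtered colimit of regular local rings along local maps.

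\begin{lemma}\label{white}
Let $f:C\to T$ be a map of connected simplicial augmented $\F$-algebras. If $H^Q_s(f)$ is bijective for $s\leq r$, then $\pi_sf$ is bijective for $s<r$.
\end{lemma}

{\em Proof.} We may assume $f$ is free. Suppose the first non-zero homotopy group of the $C$-module $T/C$ is in degree $i$. Since $\pi_0C=\F$, the same is true of $(T/C)\otimes_C\F=(T\otimes_C\F)/\F$. By \ref{std}(1), $H^Q_i(T\otimes_C\F)\neq0$. The transitivity sequence then forces $i>r$. \done

We now define the operations. Let $S_\Z(2)$ be the symmetric algebra over $\Z$ on $K(\Z,2)$. Its homotopy is the divided power algebra on $\iota_2$, and the generator $\gamma_w(\iota_2)$ of $\pi_{2w}$ lies in the $w$th symmetric power \cite{Car,Qui3}.

Let $J$ be a simplicial ring, not necessarily unital. A class $x\in\pi_2J$ is represented by a ring map from the augmentation ideal of $S_\Z(2)$ to $J$. For $w\geq1$, its divided power $\gamma_w(x)$ is the image of $\gamma_w(\iota_2)$. The loop object $\Omega^jJ$, of pointed maps from the $j$-fold smash power of the simplicial circle to $J$, is again a simplicial ring under pointwise multiplication. For $m\geq2$ and $w\geq1$, define
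$$\theta_w:\ \pi_mJ=\pi_2\Omega^{m-2}J\stackrel{\gamma_w}{\longrightarrow}\pi_{2w}\Omega^{m-2}J=\pi_{2w+m-2}J.$$
The definition gives three properties at once:
\begin{itemize}
\item[(i)] $\theta_w$ is natural for maps of non-unital simplicial rings;
\item[(ii)] for $m\geq3$, $\theta_w$ is compatible with the identification $\pi_mJ=\pi_{m-1}\Omega J$;
\item[(iii)] $\theta_w(x)$ lies in the image of $\pi_*(J^w)\to\pi_*J$.
\end{itemize}

\begin{lemma}\label{nonzero}
Let $\operatorname{char}\F=p>0$, let $n\geq2$, and let $q$ be a power of $p$. Then $\theta_q(\iota_n)$ has non-zero image in $Q\pi_*S(\F,n)$.
\end{lemma}

{\em Proof.} For a pointed simplicial set $Z$, let $SP(Z)$ be the free commutative monoid on $Z$, with the base point as unit. The substitution $z\mapsto[z]-1$ identifies the symmetric algebra on the reduced chains of $Z$ with the monoid algebra $\F[SP(Z)]$. Take $Z=\mathbb{S}^n$, the $n$-fold smash power of the circle. The Dold-Thom theorem gives an isomorphism of algebras
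$$\pi_*S(\F,n)\cong H_*(K(\Z,n);\F).$$

The natural map $\mathbb{S}^{n-2}\wedge SP(\mathbb{S}^2)\to SP(\mathbb{S}^n)$ is a homomorphism in the second variable. It therefore induces a ring map from the augmentation ideal of $\F[SP(\mathbb{S}^2)]$ to $\Omega^{n-2}\F[SP(\mathbb{S}^n)]$. On homotopy this is the iterated homology suspension $\sigma$, and it sends $\iota_2$ to $\iota_n$. Hence $\theta_q(\iota_n)=\sigma\gamma_q(\iota_2)$.

Let $u_n$ be the fundamental cohomology class of $K(\Z,n)$. Consider the Steenrod operation $\mathcal{P}=P^{q/p}\cdots P^pP^1$, where $P^i$ means $Sq^{2i}$ if $p=2$, and $\mathcal{P}=1$ if $q=1$. Since $\mathcal{P}$ is stable and $\gamma_q(\iota_2)$ generates $H_{2q}(K(\Z,2);\F)$,
$$\langle\mathcal{P}u_n,\theta_q(\iota_n)\rangle=\pm\langle\mathcal{P}u_2,\gamma_q(\iota_2)\rangle=\pm\langle u_2^q,\gamma_q(\iota_2)\rangle\neq0.$$
The class $\mathcal{P}u_n$ is primitive, so it vanishes on decomposables. \done

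Finally, for $a_1,\ldots,a_e\in P_0$, the {\em Koszul algebra} on these elements is $K=P\lt_{\Z[x_1,\ldots,x_e]}\Z$, where $x_i$ maps to $a_i$ in $P$ and to $0$ in $\Z$. We have $\pi_0K=\pi_0P/(a_1,\ldots,a_e)$. For a $P$-module $M$, the module $M\lt_PK$ is obtained by taking $e$ successive mapping cones. So if $\pi_iM=0$ for $i>b$, then $\pi_i(M\lt_PK)=0$ for $i>b+e$.

\section{Relative Postnikov Envelopes}

The Postnikov envelopes of \cite{Tur1} remove the homology of an algebra below a given degree. We need a relative version, which keeps track of an attaching map.

\begin{proposition}\label{env}
Let $R\to A$ be a map over $\F$, with $\pi_0A\to\F$ surjective. Suppose $n\geq2$ and $D_n(A|R;\F)\neq0$. Then there is a factorization $R\to X\to A$, with $\pi_0X\cong\pi_0A$, such that $T=A\lt_X\F$ has the following properties.
\begin{itemize}
\item[(1)] The augmentation ideal of $T$ is $n$-connective, and $H^Q_s(T)\cong D_s(A|R;\F)$ for $s>n$.
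\item[(2)] There are classes $0\neq\iota\in\pi_nT$ and $y\in\pi_{n-1}X$, with $h(y)=0$ in $D_{n-1}(X|R;\F)$, such that for every map $X\to X'$ over $\F$:
\begin{itemize}
\item[(a)] if $y$ vanishes in $\pi_*X'$, then $\iota$ lifts to $\pi_*(A\lt_XX')$;
\item[(b)] if $n\geq3$ and $\theta_w(y)$ vanishes in $\pi_*X'$, then $\theta_w(\iota)$ lifts to $\pi_*(A\lt_XX')$.
\end{itemize}
\end{itemize}
\end{proposition}

{\em Proof.} We may assume $R\to A$ is free. Let $X$ be the $(n-1)$-skeleton, generated over $R$ by the variables of simplicial degree less than $n$ and their degeneracies. Then $R\to X$ and $X\to A$ are free, $X_t=A_t$ for $t<n$, and $D_s(X|R;\F)=0$ for $s\geq n$.

The $X$-module $A/X$ is $n$-connective and degreewise free, and $T/\F=(A/X)\otimes_X\F$. Hence $T/\F$ is $n$-connective and
$$\pi_nT=\pi_n(A/X)\otimes_{\pi_0X}\F.$$
In particular, $\pi_n(A/X)\to\pi_nT$ is onto. By transitivity, the map
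$$D_s(A|R;\F)\to D_s(A|X;\F)=H^Q_s(T)$$
is bijective for $s>n$ and injective for $s=n$. This proves (1).

By \ref{std}(1), there is a non-zero $\iota\in\pi_nT$ such that $h(\iota)$ comes from $D_n(A|R;\F)$. Lift $\iota$ to $z\in\pi_n(A/X)$, and put $y=\partial z\in\pi_{n-1}X$. The universal derivation maps the exact sequence $0\to X\to A\to A/X\to0$ to
$$0\to\Omega_{X|R}\otimes_X\F\to\Omega_{A|R}\otimes_A\F\to\Omega_{A|X}\otimes_A\F\to0.$$
Thus $h(y)=\partial h(\iota)=0$.

Now put $A'=A\otimes_XX'$. Let $\Phi$ and $\Phi'$ be the homotopy fibres of $X\to A$ and $X'\to A'$, formed with path objects. The homotopy fibre of $\F\to T$ is $\Omega T$. We get maps of non-unital simplicial rings
$$\Phi\to\Phi'\to\Omega T\qquad\mbox{and}\qquad\Phi'\to X'.$$
Regard $z$ as a class in $\pi_{n-1}\Phi$, and let $z'$ be its image in $\pi_{n-1}\Phi'$. Up to signs, which do not affect the claims, $z'$ maps to $\iota$ in $\pi_{n-1}\Omega T$ and to the image of $y$ in $\pi_{n-1}X'$.

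A class in $\pi_d\Phi'$ which vanishes in $\pi_dX'$ is the boundary of a class in $\pi_{d+1}A'$. By naturality, its image in $\pi_d\Omega T=\pi_{d+1}T$ therefore lifts to $\pi_{d+1}A'$. Applying this to $z'$ gives (a). Applying it to $\theta_w(z')$, and using (i) and (ii), gives (b). \done

\begin{lemma}\label{survive}
Let $T$ and $\iota$ be as in \ref{env}, with $\operatorname{char}\F=p>0$, and let $q$ be a power of $p$. If $D_s(A|R;\F)=0$ for $n<s\leq n+2q-1$, then $\theta_q(\iota)$ has non-zero image in $Q\pi_*T$.
\end{lemma}

{\em Proof.} Choose a map $S(\pi_nT,n)\to T$ which is the identity on $\pi_n$. It is bijective on $H^Q_s$ for $s\leq n+2q-1$. By \ref{white}, it is bijective on homotopy through degree $n+2q-2$, which is the degree of $\theta_q(\iota)$. A linear form on $\pi_nT$ with value $1$ on $\iota$ gives a map $S(\pi_nT,n)\to S(\F,n)$ sending $\iota$ to $\iota_n$. Now use \ref{nonzero}. \done

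\section{The Kernel of the Hurewicz Map}

The results of this section hold in every characteristic. We begin with a base whose $\pi_0$ is a field.

\begin{theorem}\label{nil}
Let $K\to X$ be a map of simplicial rings inducing an isomorphism $\pi_0K\cong\pi_0X=k$, where $k$ is a field. Suppose $\pi_iK=0$ for $i>N$. Let $y\in\pi_mX$ satisfy $h(y)=0$ in $D_m(X|K;k)$. Then:
\begin{itemize}
\item[(1)] if $m\geq3$, $\theta_w(y)=0$ for all $w\geq m+2N-1$;
\item[(2)] if $m=2$, $\theta_w(y)=0$ for $w\gg0$.
\end{itemize}
\end{theorem}

We may assume that $\Z\to K$ and $K\to X$ are free. Let $\fm$ be the kernel of $K\to k$, and put
$$Y=X/\fm^{N+1}X,\qquad B=X/\fm X.$$
By \ref{std}(3), $\fm^c$ is $c$-connective for every $c$, and hence so is $\fm^c/\fm^{c+1}$.

\begin{lemma}\label{inj}
The map $\pi_*X\to\pi_*Y$ is injective.
\end{lemma}

{\em Proof.} The $K$-module $\fm^{N+1}$ is $(N+1)$-connective, while $K$ has no homotopy above degree $N$. So $\fm^{N+1}\to K$ is zero in the derived category of $K$-modules. Since $X$ is degreewise free over $K$, applying $-\lt_KX$ shows that $\fm^{N+1}X\to X$ is zero on homotopy. \done

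Next we filter $Y$. The $k$-algebra $B$ is free and connected. Let $I$ be its augmentation ideal and put $Q=I/I^2$, so that $\pi_*Q=D_*(X|K;k)$. By the Dold-Kan correspondence we can write $Q=Q'\oplus Q''$, with $Q'=K(\pi_1Q,1)$ and $Q''$ $2$-connective. Let $J\subseteq I$ be the preimage of $Q''$. It is an ideal of $B$.

Let $J_1$, $J_2$, $J_3$ be the preimages in $Y$ of $I$, $J$, $0$, respectively. Define simplicial ideals
$$V_r=\sum_{a+2b+3c\geq r}J_1^aJ_2^bJ_3^c\subseteq Y,$$
and let $W_r$ be the image of $V_r$ in $B$. Thus $V_rV_s\subseteq V_{r+s}$, and $V_r=Y$ for $r\leq0$.

\begin{lemma}\label{conn}
The ideal $V_r$ is $(r-2N)$-connective. Moreover, $Y/V_3=B/W_3$, and there is an exact sequence
$$0\to S^2Q'\to B/W_3\to k\oplus Q\to0.$$
\end{lemma}

{\em Proof.} Fix a simplicial degree $t$. After an affine change of variables, the polynomial generators of $B_t$ lie in $I_t$ and project to the union of a basis of $Q'_t$ and a basis of $Q''_t$. Give the two kinds of variables weights $1$ and $2$, respectively, and lift them to $Y_t$. The lifts are polynomial generators of $Y_t$ over $K_t/\fm_t^{N+1}$, as one sees by passing to the associated graded of the finite $\fm_t$-adic filtration.

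In these coordinates, $(V_r)_t$ is the sum of the groups $\fm_t^c\mu$, where $\mu$ is a monomial and $3c+\operatorname{wt}(\mu)\geq r$. Likewise, $(W_r)_t$ is spanned by the monomials of weight at least $r$. This gives the statements about $V_3$ and $W_3$.

It also gives $I^r\subseteq W_r$, and the following equalities of simplicial subobjects of $I^j/I^{j+1}=S^jQ$ and of $\fm^cY/\fm^{c+1}Y=(\fm^c/\fm^{c+1})\otimes_kB$, for $0\leq c\leq N$:
\begin{align}
(W_r\cap I^j)/(W_r\cap I^{j+1})&=\bigoplus_{a+b=j,\ a+2b\geq r}S^aQ'\otimes S^bQ'',\label{g1}\\
(V_r\cap\fm^cY)/(V_r\cap\fm^{c+1}Y)&=(\fm^c/\fm^{c+1})\otimes_kW_{r-3c}.\label{g2}
\end{align}
By \ref{std}(2), each quotient (\ref{g1}) is $r$-connective. By \ref{std}(3), so is $I^r$. Hence $W_r$ is $r$-connective. The quotient (\ref{g2}) is therefore $(r-2c)$-connective. Since $c\leq N$ and $\fm^{N+1}Y=0$, the ideal $V_r$ is $(r-2N)$-connective. \done

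{\em Proof of Theorem \ref{nil}.} Suppose first that $m\geq2$ and that $y$ vanishes in $\pi_m(Y/V_3)$. Then its image in $\pi_mY$ comes from $\pi_mV_3$. By (i) and (iii), the image of $\theta_w(y)$ in $\pi_*Y$ comes from $\pi_{2w+m-2}V_{3w}$. By \ref{conn}, this group is zero when
$$2w+m-2<3w-2N,$$
that is, when $w\geq m+2N-1$. For such $w$, Lemma \ref{inj} gives $\theta_w(y)=0$.

In general, $h(y)=0$ and the exact sequence of \ref{conn} show that the image of $y$ in $\pi_m(Y/V_3)$ comes from $\pi_mS^2Q'$. This group is zero for $m\geq3$, which proves (1).

For $m=2$, this group is spanned by products of pairs of elements of $\pi_1Q$. The map $\pi_1X\to\pi_1Q$ is onto, because $\pi_0(\fm X)=\pi_0(I^2)=0$. So we can write
$$y=y'+a_1b_1+\cdots+a_lb_l,\qquad a_i,b_i\in\pi_1X,$$
where $y'$ vanishes in $\pi_2(Y/V_3)$. By the first paragraph, $\gamma_j(y')=0$ for $j>2N$. Also $\gamma_j(a_ib_i)=0$ for $j\geq2$, since the free simplicial ring on two classes of degree $1$ has no homotopy above degree $2$. The formula $\gamma_w(u+v)=\sum_j\gamma_j(u)\gamma_{w-j}(v)$ now gives $\gamma_w(y)=0$ for $w>2N+l$. \done

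We now allow any bounded base. Call a map $X\to X'$ {\em tame} if $-\lt_XX'$ carries bounded modules to bounded modules.

\begin{proposition}\label{tame}
Let $R\to X$ be a map over $\F$, with $R$ bounded. Let $y\in\pi_mX$ satisfy $h(y)=0$ in $D_m(X|R;\F)$.
\begin{itemize}
\item[(1)] If $m\geq2$, there is a tame map $X\to X'$ over $\F$ such that $\theta_w(y)$ vanishes in $\pi_*X'$ for $w\gg0$.
\item[(2)] If $m=1$ and $R=\F$, there is a tame map $X\to X'$ over $\F$ such that $y$ vanishes in $\pi_1X'$.
\end{itemize}
\end{proposition}

{\em Proof.} (1) For a subring $\Lambda\subseteq\pi_0R$, let $R_\Lambda\subseteq R$ be its preimage. This is a union of components of $R$. So $\pi_0R_\Lambda=\Lambda$ and $\pi_iR_\Lambda=\pi_iR$ for $i>0$, and in particular $R_\Lambda$ is bounded. Define $X_\Gamma$ in the same way for $\Gamma\subseteq\pi_0X$.

The pair $R\to X$ is the filtered union of the pairs $R_\Lambda\to X_\Gamma$, where $\Lambda$ and $\Gamma$ are finitely generated rings and $\Gamma$ contains the image of $\Lambda$. The class $y$ belongs to each $\pi_mX_\Gamma$. Since $D_m$ commutes with filtered colimits, we can fix such a pair with $h(y)=0$ in $D_m(X_\Gamma|R_\Lambda;\F)$.

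Choose a map of $R_\Lambda$-algebras $P=R_\Lambda[t_1,\ldots,t_r]\to X_\Gamma$ which is onto on $\pi_0$. The kernel $\wp$ of $\pi_0P\to\F$ is a prime ideal of a Noetherian ring. Let $P_\wp$ be obtained by inverting the elements of $P_0$ that are non-zero in $\F$. Let $K$ be the Koszul algebra over $P_\wp$ on lifts of finitely many generators of $\wp$. Then $P\to K$ is a tame map over $\F$, the ring $K$ is bounded, and $\pi_0K$ is the residue field $k\subseteq\F$ of $\wp$. Put
$$X''=X_\Gamma\lt_PK,\qquad X'=X\lt_PK.$$
The map $X\to X'$ is tame. The ring $\pi_0X''$ is a quotient of $k$ that maps to $\F$, so it equals $k$.

By naturality, the image of $y$ in $\pi_mX''$ has zero Hurewicz image in $D_m(X''|K;\F)=D_m(X''|K;k)\otimes_k\F$. By Theorem \ref{nil}, $\theta_w(y)$ vanishes in $\pi_*X''$ for $w\gg0$. Hence it vanishes in $\pi_*X'$.

(2) Argue in the same way, with $\Lambda=\F$ and $\Gamma$ a finitely generated $\F$-algebra. Now $P=\F[t_1,\ldots,t_r]$, and $\wp$ is generated by a regular sequence, so we may take $K\simeq\F$. Then $X''$ is a connected augmented $\F$-algebra, and $h:\pi_1X''\to H^Q_1(X'')$ is bijective by \ref{std}(1). So $y$ vanishes in $\pi_1X''$. \done

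\section{Vanishing and Gaps in Andr\'e-Quillen Homology}

In the three proofs that follow, $\operatorname{char}\F=p>0$ and $q$ denotes a power of $p$.
\bigskip

{\em Proof of Theorem \ref{main}.} We begin with (2). Adjoin to both $R$ and $A$ one polynomial variable for each element of $\F$, mapping to that element. This preserves boundedness and does not change $D_*(A|R;\F)$. So we may assume $\pi_0A\to\F$ is onto.

Suppose the last non-zero group $D_n(A|R;\F)$ has $n\geq3$. Take $X$, $T$, $\iota$ and $y$ from Proposition \ref{env}, and take $X\to X'$ from Proposition \ref{tame}(1). For $q\gg0$, the class $\theta_q(\iota)$ lifts to $\pi_{2q+n-2}(A\lt_XX')$. Since $A\lt_XX'$ is bounded, $\theta_q(\iota)=0$ for $q\gg0$. This contradicts Lemma \ref{survive}.

For (1), base change lets us replace $R\to A$ by $\F\to A\lt_R\F$. Thus $R=\F$ and $A$ is bounded. By (2), $H^Q_s(A)=0$ for $s\geq3$. If $H^Q_2(A)\neq0$, apply \ref{env} with $n=2$, and then \ref{tame}(2). The class $\iota$ lifts to the bounded ring $A\lt_XX'$. By naturality, $\theta_q(\iota)=0$ for $q\gg0$, again contradicting \ref{survive}. \done

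{\em Proof of Theorem \ref{qb}.} By \ref{std}(2), the homotopy of $S(W,1)$ is generated in degree $1$, so this algebra is $Q$-bounded.

Conversely, suppose the last non-zero group $H^Q_n(A)$ has $n\geq2$. Apply \ref{env} with $R=\F$ and $X'=X$. The algebra $X$ is connected. If $n=2$, then $y=0$ by \ref{std}(1). If $n\geq3$, then $\theta_q(y)=0$ for $q\gg0$, by Theorem \ref{nil} with $K=\F$. In both cases $\theta_q(\iota)$ lifts to $\pi_*A$ for $q\gg0$. By \ref{survive}, the lifts are indecomposable, so $A$ is not $Q$-bounded.

Hence a $Q$-bounded $A$ has $H^Q_s(A)=0$ for $s\geq2$, and Lemma \ref{white} gives $A\simeq S(H^Q_1(A),1)$. \done

{\em Proof of Theorem \ref{gap}.} Take $X$, $T$, $\iota$ and $y$ from \ref{env}. Let $K$ be the Koszul algebra over $R$ on lifts of the $e$ given generators. Put $X'=X\lt_RK$ and $N=b+e$. Then $\pi_0K=\pi_0X'=\F$. Neither $K$ nor $A\lt_XX'=A\lt_RK$ has homotopy above degree $N$.

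Let $q$ be the least power of $p$ with $q\geq n+2N-2$. Theorem \ref{nil}(1), applied to $K\to X'$ with $m=n-1$, shows that $\theta_q(y)$ vanishes in $\pi_*X'$. So $\theta_q(\iota)$ lifts to $\pi_{2q+n-2}(A\lt_RK)$, and this group is zero. By \ref{survive}, $D_s(A|R;\F)\neq0$ for some $s$ with
$$n<s\leq n+2q-1<n+2p(n+2N)=(2p+1)n+4pN.$$
\done

We close with three examples which show that the remaining hypotheses are needed. The first two illustrate the known failure of Quillen's conjectures for general non-Noetherian rings; see \cite[\S8]{Iye}.
\bigskip

{\em Example 1 (the characteristic).} Let $\operatorname{char}\F=0$ and let $n\geq3$ be odd. Let $P=\F[t_1,\ldots,t_n]$, and let $E$ be its top local cohomology module at the origin, so that $E\lt_P\F\simeq K(\F,n)$. The square-zero extension $A=P\oplus E$ is an ordinary ring, and
$$A\lt_P\F\simeq\F\oplus K(\F,n)\simeq S(\F,n).$$
So the last non-zero group $H^Q_s(A)$ is in degree $n$, and both parts of \ref{main} fail for $\F\to A$.
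\bigskip

{\em Example 2 (the coefficients).} Let $\F=\F_p$ and $\Lambda=\F[t_1^{1/p^\infty},\ldots,t_n^{1/p^\infty}]$, and let $\fn$ be the ideal of the origin. Since $\Lambda$ is perfect, its cotangent complex over $\F$ vanishes. The Koszul complexes on the sequences $t_1^{1/p^j},\ldots,t_n^{1/p^j}$ show that $\F\lt_\Lambda\F\simeq\F$, and that $\F$ has flat dimension at most $n$ over $\Lambda$.

For $w\geq1$, the homotopy of the derived symmetric power $\mathbf{L}S^w_\Lambda(\F)$ is killed by $a^w$ for all $a\in\fn$, hence by $\fn$. So this object is unchanged by $-\lt_\Lambda\F$, and is therefore equivalent to $\F$. Thus the derived symmetric algebra of the $\Lambda$-module $\F$ is the reduced ring $A=\Lambda[x]/(\fn x)$, and
$$D_s(A|\F;M)\cong\operatorname{Tor}^\Lambda_s(\F,M)$$
for all $A$-modules $M$. This functor vanishes for $s>n$. For $s=n$ it is non-zero on $M=\Lambda/(t_1,\ldots,t_n)$. So no bound as in \ref{main} holds for general coefficients.
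\bigskip

{\em Example 3 (connectedness).} Let $P=\F[t]$, $E=P[t^{-1}]/P$ and $n\geq2$. Let $A$ be the derived symmetric $P$-algebra on $K(E,n-1)$. The connecting map $K(E,n-1)\to K(P,n)$ is an equivalence modulo $t$, and its source vanishes when $t$ is inverted. The same then holds for its positive derived symmetric powers. Hence
$$\pi_iA\cong E\otimes_\F\pi_{i+1}S(\F,n)\qquad\mbox{for }i>0.$$
These modules are $t$-divisible, so $Q\pi_*A$ is concentrated in degree $0$. Yet $H^Q_*(A)$ is one dimensional in degrees $0$ and $n$, and zero otherwise. So Theorem \ref{qb} fails for non-connected algebras, even those with finite-type homology.

\end{document}
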